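\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Ro}{\mathcal{R}}

\title{A cell-like compactification of the spine of outer space\\ which is small at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A compactification of the spine of outer space is \emph{small at infinity} if sets of bounded diameter shrink to points as they approach the boundary. The usual compactifications by translation lengths do not have this property. For all $N\ge 3$, we construct an $\Out(F_N)$-equivariant metrizable compactification of the spine which is both small at infinity and cell-like. Torsion-free subgroups of finite index in $\Out(F_N)$ therefore satisfy the \v{C}ech form of the conditions of Carlsson and Pedersen, which partly answers a question of Bridson and Vogtmann. The boundary is built from convex families of weighted sums of lengths of primitive elements. We also show that every map from a neighborhood of infinity in the spine to a finite complex is homotopic, near infinity, to a slowly oscillating map.
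\end{abstract}

\section*{Introduction}

Culler and Vogtmann's \emph{outer space} $CV_N$ parametrizes the marked metric graphs of volume one with fundamental group $F_N$. It retracts onto its \emph{spine} $X$, a contractible simplicial complex on which $\Out(F_N)$ acts properly and cocompactly \cite{CV86}. Culler and Morgan compactified outer space by means of the translation lengths of the elements of $F_N$ \cite{CM87}. Horbez described the compactification obtained when only primitive elements are used \cite{Hor14}, and identified it with the horofunction compactification of the Lipschitz metric \cite{Hor16}. Bestvina and Horbez then blew up the Culler--Morgan compactification to get an absolute retract \cite{BH19}.

These compactifications lack one of the main features of the boundary of a hyperbolic or CAT(0) group. A metrizable compactification of $X$ is \emph{small at infinity} if, whenever a sequence $(x_n)$ in $X$ converges to a boundary point, every sequence at bounded distance from $(x_n)$ converges to the same point. To see that this fails, let $\{a,b,c,\dots\}$ be a basis of $F_N$, let $u:=aba^{-1}b^{-1}$, and let $\Phi$ send $b$ to $ba$, send $c$ to $cu$, and fix the rest of the basis. For any marked rose $\rho$, the ratio between the lengths of $c$ and $b$ in $\Phi^{-n}\rho$ tends to $||u||_\rho/||a||_\rho$. This limit is $4$ for the basis $\{a,b,c,\dots\}$, and $2$ for the basis $\{ab,b,c,\dots\}$. So two sequences at constant distance have different limits.

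Smallness alone is easy to achieve, for instance by adding a single point. The problem is to achieve it while keeping the compactified space homotopically trivial. Compactifications with both properties go back to Farrell and Hsiang's work on the Novikov conjecture \cite{FH81}. They are the hypothesis of the splitting theorems of Carlsson and Pedersen \cite{CP95,CP98} and of Rosenthal \cite{Ros04}, and they underlie Bestvina's notion of a boundary of a group \cite{Bes96}. They exist for hyperbolic groups by work of Bestvina and Mess \cite{BM91}, and for mapping class groups by work of Hamenst\"adt \cite{Ham25}. Bridson and Vogtmann asked whether the spine of outer space has a compactification satisfying Rosenthal's conditions \cite[Question 5]{BV06}. Since then, Bestvina, Guirardel and Horbez have proved the Novikov conjecture on higher signatures for $\Out(F_N)$ by another route, namely boundary amenability \cite{BGH22}. The work of Osin, Toyosawa and Yang on proper proximality \cite{OTY26} gives compactifications that are small at infinity and carry no invariant probability measure, but it does not control their topology.

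A compact metrizable space is \emph{cell-like} if every continuous map from it to a finite simplicial complex is nullhomotopic. Equivalently, it has the shape (or \v{C}ech homotopy type) of a point. Our main result is the following.

\begin{theo}\label{intro-main}
Let $N\ge 3$. There exists a compact metrizable space $\widehat X$, containing the spine $X$ of $CV_N$ as a dense open subset, such that
\begin{itemize}
\item the action of $\Out(F_N)$ extends to an action on $\widehat X$ by homeomorphisms, and
\item the compactification $\widehat X$ is small at infinity, and
\item the space $\widehat X$ is cell-like.
\end{itemize}
\end{theo}

Theorem \ref{intro-main} falls short of a complete answer to Bridson and Vogtmann's question in two ways. We obtain contractibility in the sense of \v{C}ech only, and we do not treat the conditions that Rosenthal imposes on the fixed sets of nontrivial finite subgroups. We also make no claim about the dimension or the local topology of $\widehat X$. The \v{C}ech form is however the one required in \cite{CP98}, and it is enough for the boundary to compute the cohomology of the group at infinity.

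\begin{cor}\label{intro-cor}
Let $N\ge 3$.
\begin{enumerate}
\item Let $\Gamma$ be a torsion-free subgroup of finite index in $\Out(F_N)$. For every ring $R$, the assembly map $H_*(B\Gamma;\mathbf K(R))\to K_*(R\Gamma)$ is split injective. The same holds in $L^{-\infty}$-theory for every ring with involution $R$ such that $K_{-i}(R)=0$ for all large $i$.
\item The reduced \v{C}ech cohomology of $\widehat X\smallsetminus X$ is concentrated in degree $2N-4$, where it is equivariantly isomorphic to the dualizing module of $\Out(F_N)$.
\end{enumerate}
\end{cor}

The proof also yields a statement which does not mention any compactification. A map $u$ from a neighborhood of infinity in $X$ to a metric space is \emph{slowly oscillating} if for all $D>0$, the diameter of the image of the $D$-ball centered at $x$ tends to $0$ as $x$ goes to infinity.

\begin{theo}\label{intro-slow}
Let $N\ge 3$. Every continuous map from a neighborhood of infinity in $X$ to a finite simplicial complex is homotopic, on some smaller neighborhood of infinity, to a slowly oscillating map.
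\end{theo}

Here is the idea of the construction. Each rose determines finitely many primitive conjugacy classes, its \emph{candidates}. Their total length is a function on the set of all roses, and we consider the convex combinations of these functions. By Whitehead's theorem, finitely many signs decide whether such a function achieves its minimum in a given finite set of roses. We call this list of signs a \emph{pattern}. By a theorem of Culler and Vogtmann, the functions whose minima are far away form a homotopy model for the end of $X$.

The pattern attached to a point $x\in X$ may jump when $x$ moves by a bounded amount. We therefore record the set of \emph{all} patterns of convex combinations coming from the $R$-ball centered at $x$. This set grows with $R$, so the number of times it changes is bounded independently of $x$. For most values of $R$ it is thus the same at $x$ and at nearby points, and averaging over $R$ gives a slowly oscillating map. Convexity ensures that each of these sets of patterns is contractible, so that the averaging loses no homotopical information.

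Several ingredients come from elsewhere. Minimizing convex combinations of length functions is the idea behind Kerckhoff's lines of minima \cite{Ker92}, which Hamenst\"adt adapted to outer space \cite{Ham14}. Bestvina and Feighn used length functions to study the end of $\Out(F_N)$ \cite{BF00}. Modelling convex sets by posets of sign vectors is standard in the theory of oriented matroids \cite{BLSWZ}, and averaging over a long range of radii is familiar from proofs of Yu's property A \cite{Yu00}.

\medskip

Section \ref{sec-spine} collects the results we use about the spine, and some tools from homotopy theory. In Section \ref{sec-sums}, we model the end of $X$ by weighted sums of primitive lengths. The boundary is defined in Section \ref{sec-patterns}. In Section \ref{sec-slow}, we construct the map along which it is glued to $X$. The boundary and its $\Out(F_N)$-action are canonical, while the gluing involves choices. The three statements above are proved in Section \ref{sec-end}.

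\section{Outer space and its spine}\label{sec-spine}

We fix $N\ge 3$, and let $G:=\Out(F_N)$.

\subsection{The spine}

The spine $X$ is the geometric realization of the poset of marked graphs of rank $N$ whose vertices all have valence at least $3$, ordered by forest collapses. It is a contractible, locally finite, finite-dimensional complex, on which $G$ acts simplicially, properly and cocompactly \cite{CV86}. We give it the path metric $d$ in which simplices are regular with edges of length $1$.

The \emph{roses} are the marked graphs with one vertex. They form a single $G$-orbit $\Ro$, and we fix a rose $o$. Every vertex of $X$ is at distance at most $1$ from a rose. We denote by $\mathrm{st}(\rho)$ the closed star of a rose $\rho$ in the \emph{reduced spine}, the subcomplex spanned by the graphs without separating edges. (Our arguments apply without change if $X$ is replaced by the reduced spine.)

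A \emph{neighborhood of infinity} will mean a subcomplex of $X$ with bounded complement. Every bounded set is disjoint from such a subcomplex.

\begin{lemma}\label{bounded-homotopy}
Let $Y\subseteq X\times X$ be a closed subpolyhedron on which $d$ is bounded. Then the two projections $Y\to X$ are joined by a homotopy whose tracks have bounded diameter.
\end{lemma}

\begin{proof}
Since $X$ is contractible and cocompact, for all $R$ there exists $R'$ such that every $R$-ball contracts in the concentric $R'$-ball. Triangulate $Y$ so that each simplex lies in a product of two simplices of $X$, and build the homotopy over the successive skeleta. There are finitely many steps, and the bound on diameters is uniform at each step.
\end{proof}

\subsection{Minimizing lengths over roses}

A rose $\rho$ determines a basis of $F_N$, up to conjugation, permutation and inversions. Its universal cover $T_\rho$ is given edges of length $1$. The translation length $||w||_\rho$ of a conjugacy class $w$ in $T_\rho$ is its cyclically reduced length in this basis, and $||gw||_{g\rho}=||w||_\rho$ for all $g\in G$. For a finite set $W$ of conjugacy classes, we let $||W||_\rho:=\sum_{w\in W}||w||_\rho$.

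Two roses are \emph{neighbors} if their bases differ by a Whitehead automorphism. This relation is $G$-invariant, and each rose has finitely many neighbors.

\begin{theo}\label{Whitehead} (Whitehead \cite{Whi36}, see also \cite[Section I.4]{LS77})
Let $W$ be a finite set of conjugacy classes, and let $\rho\in\Ro$. If $||W||_\rho\le||W||_{\rho'}$ for all neighbors $\rho'$ of $\rho$, then this inequality holds for all $\rho'\in\Ro$.
\end{theo}

\begin{theo}\label{CV} (Culler--Vogtmann \cite[Section 6]{CV86})
Let $W$ be a finite set of conjugacy classes. The union of the stars $\mathrm{st}(\rho)$, over all roses $\rho$ which minimize $||W||_\rho$, is contractible.
\end{theo}

The \emph{candidates} of a rose $\sigma$ are the primitive conjugacy classes of length $1$ or $2$ in $\sigma$. They form a finite set $W_\sigma$, and $W_{g\sigma}=gW_\sigma$ for all $g\in G$. We need the following special case of White's theorem.

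\begin{theo}\label{White} (White, see \cite[Proposition 3.15]{FM11})
For all $\sigma,\rho\in\Ro$, there exists an $F_N$-equivariant map $T_\sigma\to T_\rho$ with Lipschitz constant $\max_{w\in W_\sigma}||w||_\rho/||w||_\sigma$.
\end{theo}

\subsection{Tools from homotopy theory}

We denote by $\mathcal H$ the category obtained from topological spaces by inverting weak homotopy equivalences. Its morphisms between CW complexes are the homotopy classes of continuous maps. We denote by $|\mathcal O|$ the geometric realization of a finite poset $\mathcal O$, and view its points as probability measures supported on chains. We also regard $\mathcal O$ itself as a topological space, whose open sets are the upper sets. We will use four classical facts.

\begin{itemize}
\item[(T1)] \emph{The carrier lemma.} Suppose that a weakly contractible subspace $Y_\sigma$ of a space $Y$ is assigned to each simplex $\sigma$ of a simplicial complex $P$, with $Y_\sigma\subseteq Y_\tau$ when $\sigma\subseteq\tau$. Then there is a continuous map $P\to Y$ sending each $\sigma$ into $Y_\sigma$, and any two such maps are homotopic. This is proved by induction on skeleta.

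\item[(T2)] (Quillen \cite{Qui78}) Let $\mathcal D$ be a subposet of a finite poset $\mathcal S$. If $\{c\in\mathcal D\mid c\le S\}$ has contractible realization for all $S\in\mathcal S$, then the inclusion $|\mathcal D|\to|\mathcal S|$ is a homotopy equivalence.

\item[(T3)] (McCord \cite{McC66}) The map $|\mathcal O|\to\mathcal O$ sending a point to the largest element of its support is a weak homotopy equivalence. So is every continuous map $Y\to\mathcal O$ for which the preimage of each set $\{\omega'\mid\omega'\ge\omega\}$ is contractible.

\item[(T4)] (Smale \cite{Sma57}) A proper surjection between separable locally compact polyhedra, whose fibers are contractible compact polyhedra, is a weak homotopy equivalence.
\end{itemize}

\section{Weighted sums of primitive lengths}\label{sec-sums}

\subsection{Sets of minima}

Let $\Delta$ be the set of finitely supported probability measures on $\Ro$. We view it as the full simplex with vertex set $\Ro$, with the weak topology. The face spanned by a finite set $A$ is denoted by $\Delta_A$. Every compact subset of $\Delta$ lies in such a face. For $\mu\in\Delta$ and $\rho\in\Ro$, let
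\[
\ell_\mu(\rho):=\sum_{\sigma\in\Ro}\mu(\sigma)\,||W_\sigma||_\rho .
\]
This is an affine function of $\mu$, and $\ell_{g\mu}(g\rho)=\ell_\mu(\rho)$ for all $g\in G$.

\begin{lemma}\label{kappa}
For all $R\ge 0$, there exists $\kappa(R)$ such that for all roses $\sigma,\rho,\rho'$ with $d(\sigma,\rho)\le R$ and $d(\rho,\rho')\ge\kappa(R)$, we have $||W_\sigma||_\rho<||W_\sigma||_{\rho'}$.
\end{lemma}

\begin{proof}
By equivariance we may assume that $\sigma=o$. Let $L$ be the maximum of $||W_o||_\rho$ over the finitely many roses within distance $R$ of $o$. It suffices to show that only finitely many roses $\rho'$ satisfy $||W_o||_{\rho'}\le L$.

Fix a vertex $v$ of $T_o$, and a basis $a_1,\dots,a_N$ whose elements move $v$ by $1$. Theorem \ref{White} gives an $L$-Lipschitz equivariant map $T_o\to T_{\rho'}$. Let $v'$ be a vertex within distance $\frac12$ of the image of $v$. Each $a_i$ moves $v'$ by at most $L+1$, so it is a word of length at most $L+1$ in the basis read at $v'$. There are finitely many possibilities for these $N$ words, and they determine that basis, hence also $\rho'$.
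\end{proof}

Let $\Min(\mu)$ be the set of roses at which $\ell_\mu$ is minimal, and let $K(\mu)$ be the union of their stars.

\begin{prop}\label{minima}
Let $A\subseteq\Ro$ be finite and nonempty.
\begin{enumerate}
\item The sets $\Min(\mu)$ with $\mu\in\Delta_A$ are nonempty, and are all contained in one finite set.
\item For all $\mu\in\Delta_A$, the complex $K(\mu)$ is contractible.
\item If $\mu\in\Delta_A$ and $\ell_\mu(\rho)\le\ell_\mu(\rho')$ for all neighbors $\rho'$ of $\rho$, then $\rho\in\Min(\mu)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\rho_0\in A$. By Lemma \ref{kappa}, we have $\ell_\mu(\rho')>\ell_\mu(\rho_0)$ for all $\mu\in\Delta_A$ as soon as $d(\rho_0,\rho')\ge\kappa(\mathrm{diam}\,A)$. This proves the first assertion.

Suppose that $\mu$ has rational weights. Some positive multiple of $\ell_\mu$ then has the form $\rho\mapsto\sum_j n_j||w_j||_\rho$, where the $w_j$ are distinct primitive classes and the $n_j$ are positive integers. This is the function $\rho\mapsto||W||_\rho$, where $W$ consists of the pairwise distinct classes $w_j^{n_j}$. So the last two assertions hold for $\mu$, by Theorems \ref{CV} and \ref{Whitehead}.

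Now let $\mu\in\Delta_A$ be arbitrary. By the first assertion, the set of $\mu'\in\Delta_A$ with $\Min(\mu')=\Min(\mu)$ is defined by finitely many linear equations and inequalities with integer coefficients. It therefore contains a rational point, and the second assertion follows. Finally, the measures in $\Delta_A$ which satisfy the hypothesis of the third assertion for a given $\rho$ form a polytope with rational vertices. The rose $\rho$ is a minimum for each of these vertices, hence for all their convex combinations.
\end{proof}

\subsection{Escaping measures}

From now on, the letter $B$ always denotes a finite subset of $\Ro$. Let
\[
U_B:=\{\mu\in\Delta\mid \Min(\mu)\cap B=\emptyset\}.
\]
By Proposition \ref{minima}, a measure $\mu$ belongs to $U_B$ if and only if every $\rho\in B$ has a neighbor $\rho'$ with $\ell_\mu(\rho')<\ell_\mu(\rho)$. In particular $U_B$ is open. We have $gU_B=U_{gB}$, and $U_{B'}\subseteq U_B$ when $B\subseteq B'$.

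For $x\in X$ and $R\ge 2$, let $C(x,R)$ be the face of $\Delta$ spanned by the roses within distance $R$ of $x$. Send each vertex of $X$ to a rose at distance at most $1$ from it, and extend affinely on simplices. This defines a continuous map
\[
\iota:X\to\Delta,\qquad\text{with }\iota(x)\in C(x,2)\text{ for all }x\in X.
\]

\begin{lemma}\label{escape}
For all $B$ and all $R\ge 2$, the following holds for every $x\in X$ outside some bounded set.
\begin{enumerate}
\item We have $C(x,R)\subseteq U_B$.
\item If $\mu\in U_B$ and $\Min(\mu)$ contains a rose within distance $R$ of $x$, then the convex hull of $\{\mu\}\cup C(x,R)$ is contained in $U_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $d(x,B)\ge R+\kappa(2R)$, and let $\rho$ be any rose within distance $R$ of $x$. By Lemma \ref{kappa}, the face $C(x,R)$ is contained in the convex set
\[
\{\nu\in\Delta\mid\ell_\nu(\rho)<\ell_\nu(\rho')\text{ for all }\rho'\in B\},
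\]
which is itself contained in $U_B$. In the situation of the second assertion, we choose $\rho\in\Min(\mu)$. This convex set then also contains $\mu$.
\end{proof}

\subsection{Escaping measures model the end of the spine.}

\begin{prop}\label{end}
Let $B\subseteq\Ro$ be finite, and let $V$ be a neighborhood of infinity such that $\iota(V)\subseteq U_B$. For every sufficiently large finite set $B'\supseteq B$, there exists a morphism $m:U_{B'}\to V$ in $\mathcal H$ such that
\begin{itemize}
\item the composition $\iota\circ m$ is the inclusion $U_{B'}\to U_B$, and
\item for every sufficiently small neighborhood of infinity $V'$, we have $\iota(V')\subseteq U_{B'}$, and the composition $m\circ\iota$ is the inclusion $V'\to V$.
\end{itemize}
\end{prop}

\begin{proof}
Let $E:=\{(\mu,y)\in\Delta\times X\mid y\in K(\mu)\}$, and let $p:E\to\Delta$ and $q:E\to X$ be the projections. For a finite set $A$, the preimage $p^{-1}(\Delta_A)$ is the union of the sets
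\[
\{\mu\in\Delta_A\mid\rho\in\Min(\mu)\}\times\mathrm{st}(\rho).
\]
By Proposition \ref{minima}, it is a compact polyhedron, and the fibers of $p$ are contractible finite complexes. So (T4) shows that $p$ is a weak homotopy equivalence over the open subset $\Delta_A\cap U_{B'}$ of $\Delta_A$. Let $E_{B'}:=p^{-1}(U_{B'})$. Since compact subsets of $\Delta$ lie in finite faces, the map $p:E_{B'}\to U_{B'}$ is a weak homotopy equivalence.

If $(\mu,y)\in E_{B'}$, then $y$ is within distance $1$ of a rose in $\Min(\mu)$, and this rose is not in $B'$. So if $B'$ is large enough, then $y\in V$, and Lemma \ref{escape} applies at $y$ for the set $B$ and $R=2$. We define $m:=q\circ p^{-1}$. By Lemma \ref{escape}, the segment from $\mu$ to $\iota(y)$ stays in $U_B$. These segments give a homotopy in $U_B$ from $p$ to $\iota\circ q$, which proves the first assertion.

Let $E':=\{(x,y)\in X\times X\mid y\in K(\iota(x))\}$, with projections $p'$ and $q'$. Since $\iota$ is affine on simplices, $E'$ is a closed subpolyhedron of $X\times X$, and $p'$ is proper. By (T4), the map $p'$ is a weak homotopy equivalence over every subcomplex of $X$. If $\rho$ is a rose within distance $2$ of $x$, then the support of $\iota(x)$ is within distance $4$ of $\rho$, so $\Min(\iota(x))$ is within distance $\kappa(4)$ of $\rho$. Hence $d\le\kappa(4)+3$ on $E'$, and Lemma \ref{bounded-homotopy} gives a homotopy from $p'$ to $q'$ with bounded tracks.

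Choose $V'$ small enough that the tracks starting in $V'$ stay in $V$, and that $\iota(V')\subseteq U_{B'}$ (Lemma \ref{escape}). The map $(x,y)\mapsto(\iota(x),y)$ sends $p'^{-1}(V')$ to $E_{B'}$. So we have $m\circ\iota\circ p'=q'=p'$ as morphisms $p'^{-1}(V')\to V$ in $\mathcal H$. The second assertion follows, since $p'$ is invertible over $V'$.
\end{proof}

\section{Patterns and the definition of the boundary}\label{sec-patterns}

We now replace the spaces $U_B$ by finite complexes, in a way that is compatible with the action of $G$.

\subsection{Patterns}

\begin{de}
The \emph{$B$-pattern} of a measure $\mu\in\Delta$ is the finite family
\[
\omega_B(\mu):=\bigl(\mathrm{sign}(\ell_\mu(\rho')-\ell_\mu(\rho))\bigr)_{(\rho,\rho')}
\]
of elements of $\{-,0,+\}$, where $\rho$ ranges over $B$ and $\rho'$ ranges over the neighbors of $\rho$.
\end{de}

We write $\omega\le\omega'$ if $\omega'$ agrees with $\omega$ wherever $\omega$ is nonzero. The map $\omega_B$ is continuous, because the condition $\omega_B(\mu)\ge\omega$ consists of strict inequalities. Since $\ell_\mu$ is affine in $\mu$, we have
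\begin{equation}\label{segment}
\omega_B(\mu_0)\le\omega_B(\mu)\ \Longrightarrow\ \omega_B\bigl((1-t)\mu_0+t\mu\bigr)=\omega_B(\mu)\ \text{ for all }t\in(0,1].
\end{equation}
Let $\mathcal O_B:=\omega_B(U_B)$. For $S\subseteq\mathcal O_B$, let $U(S):=\omega_B^{-1}(S)$. Membership in $U_B$ can be read from the $B$-pattern, so $U(\mathcal O_B)=U_B$.

\begin{lemma}\label{pattern-equivalence}
Let $Y\subseteq\Delta$ be either convex, or of the form $U(S)$. Then $\omega_B:Y\to\omega_B(Y)$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
Let $\mu_0\in Y$. In both cases, \eqref{segment} shows that the set $\{\mu\in Y\mid\omega_B(\mu)\ge\omega_B(\mu_0)\}$ is star-shaped with respect to $\mu_0$. We conclude by (T3).
\end{proof}

\subsection{The boundary}

Let $\mathcal S_B$ be the collection of all sets of the form $\omega_B(C)$, where $C$ is a nonempty convex subset of $U_B$. This is a finite poset under inclusion, and it is nonempty by Lemma \ref{escape}. Let
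\[
P_B:=|\mathcal S_B|.
\]
For $B\subseteq B'$, restricting patterns gives an order-preserving map $\mathcal S_{B'}\to\mathcal S_B$, hence a simplicial map $\res:P_{B'}\to P_B$. Every $g\in G$ induces isomorphisms $P_B\to P_{gB}$ which commute with the restriction maps.

\begin{de}
The \emph{boundary} is the inverse limit $Z:=\varprojlim_B P_B$. We denote by $z_B\in P_B$ the coordinates of a point $z\in Z$.
\end{de}

The space $Z$ is nonempty, compact and metrizable, and $G$ acts on it by homeomorphisms.

Let $S\in\mathcal S_B$. Since $S$ is the set of patterns of a convex set, Lemma \ref{pattern-equivalence} shows that it is weakly contractible. So $|S|$ is contractible by (T3), and $U(S)$ is weakly contractible by Lemma \ref{pattern-equivalence} again. By (T1), there is a continuous map
\[
s_B:P_B\to U_B
\]
which sends every simplex with largest vertex $S$ into $U(S)$.

\begin{prop}\label{model}
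The map $s_B$ is a weak homotopy equivalence. For $B\subseteq B'$, the maps $s_{B'}$ and $s_B\circ\res$ are homotopic as maps $P_{B'}\to U_B$.
\end{prop}

\begin{proof}
Both $s_{B'}$ and $s_B\circ\res$ send a simplex with largest vertex $S'$ into $U(\res(S'))$. So the second assertion follows from (T1).

For each $\omega\in\mathcal O_B$, choose a measure $\mu_\omega$ with pattern $\omega$. Let $\alpha:|\mathcal O_B|\to\Delta$ be the map which sends $\omega$ to $\mu_\omega$ and is affine on simplices. By \eqref{segment}, the composition $\omega_B\circ\alpha$ sends every point to the largest element of its support. In particular, $\alpha$ takes values in $U_B$. By (T3) and Lemma \ref{pattern-equivalence}, the map $\alpha:|\mathcal O_B|\to U_B$ is a weak homotopy equivalence.

Let $\mathcal D$ be the poset of nonempty chains in $\mathcal O_B$, so that $|\mathcal D|$ is the barycentric subdivision of $|\mathcal O_B|$. For a chain $c$, the set $\alpha(|c|)$ is convex and its set of patterns is $c$. So $\mathcal D$ is a subposet of $\mathcal S_B$. For $S\in\mathcal S_B$, the elements of $\mathcal D$ contained in $S$ span the barycentric subdivision of the contractible complex $|S|$. By (T2), the inclusion $|\mathcal D|\to P_B$ is a homotopy equivalence.

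Finally, $\alpha$ sends a simplex of $|\mathcal D|$ with largest vertex $c$ into $U(c)$. By (T1), it is homotopic to the restriction of $s_B$ to $|\mathcal D|$. Hence $s_B$ is a weak homotopy equivalence.
\end{proof}

\section{Slowly oscillating maps towards the boundary}\label{sec-slow}

\subsection{Gluing maps}

A \emph{flag} is a finitely supported probability measure on the set of nonempty subsets of $\Delta$, whose support is totally ordered by inclusion. The group $G$ acts on flags. We write $\delta_C$ for the Dirac mass at a subset $C$, and $|\cdot|_1$ for the $\ell^1$-norm.

Let $Q_B$ be the finite-dimensional simplex of probability measures on the set of subsets of $\omega_B(\Delta)$. It contains $P_B$ as a subcomplex. Pushing forward by $C\mapsto\omega_B(C)$ gives a map $\pi_B$ from flags to $Q_B$. The maps $\pi_B$ do not increase $\ell^1$-distances, and they are compatible with restrictions and with the action of $G$.

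A subset $C\subseteq\Delta$ is \emph{$B$-admissible} if $\omega_B(C)\in\mathcal S_B$. Nonempty convex subsets of $U_B$ are $B$-admissible, and $B'$-admissible sets are $B$-admissible when $B\subseteq B'$. If all sets in the support of a flag $\xi$ are $B$-admissible, then $\pi_B(\xi)\in P_B$.

\begin{de}\label{de-gluing}
A \emph{gluing map} is a map $f$ from $X$ to the set of flags with the following properties, where $f_B:=\pi_B\circ f$.
\begin{itemize}
\item[(G1)] For all $B$, the map $f_B$ is continuous, and sends some neighborhood of infinity into $P_B$.
\item[(G2)] For all $B$, the map $f_B$ is slowly oscillating.
\item[(G3)] For all $g\in G$, we have $|f(gx)-gf(x)|_1\to 0$ as $x\to\infty$.
\item[(G4)] For all $B$, the maps $s_B\circ f_B$ and $\iota$ are homotopic as maps from some neighborhood of infinity to $U_B$.
\end{itemize}
\end{de}

\subsection{Averaging over balls}

Fix an exhaustion $A_1\subseteq A_2\subseteq\dots$ of $\Ro$ by finite sets. Choose numbers $D_k>0$ with $D_{k+1}\ge D_k+1$, such that the conclusions of Lemma \ref{escape} hold for all $B\subseteq A_k$ and $R=3(k+2)$ whenever $d(o,x)\ge D_k$. They then also hold for all smaller $R\ge 2$. Let $\psi$ be the function which equals $2$ on $[0,D_1]$, equals $k+1$ at $D_k$, and is affine in between. Let $r(x):=\psi(d(o,x))$. The function $r$ is $1$-Lipschitz, it tends to infinity, and it has the following property.
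\begin{itemize}
\item[$(*)$] For all $B$, the conclusions of Lemma \ref{escape} hold with $R=3r(x)$ for all $x$ outside a bounded set.
\end{itemize}
We define a flag by
\[
f^0(x):=\int_1^2\delta_{C(x,\,t\,r(x))}\,dt .
\]

\begin{prop}\label{averaging}
The map $f^0$ is a gluing map.
\end{prop}

\begin{proof}
(G1) Fix $x\in X$. For all but finitely many $t\in[1,2]$, no rose is at distance exactly $t\,r(x)$ from $x$. For such $t$, we have $C(y,t\,r(y))=C(x,t\,r(x))$ for all $y$ close to $x$. So $f^0$ is continuous for the $\ell^1$-norm, by dominated convergence. By $(*)$, when $x$ is far enough, all sets in the support of $f^0(x)$ are convex subsets of $U_B$.

\medskip

(G2) Let $D>0$, let $d(x,y)\le D$, and let $\epsilon:=3D/r(x)$. We assume that $x$ is far enough that $r(x)\ge 3D+2$. Since $|r(x)-r(y)|\le D$, for all $t\in[1,2]$ we have
\[
C\bigl(x,(t-\epsilon)r(x)\bigr)\subseteq C\bigl(y,t\,r(y)\bigr)\subseteq C\bigl(x,(t+\epsilon)r(x)\bigr).
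\]
Let $n_B$ be the cardinality of $\omega_B(\Delta)$. The set $\omega_B(C(x,t\,r(x)))$ is nondecreasing in $t$, so it changes for at most $n_B$ values of $t$. If $t$ is at distance greater than $\epsilon$ from these values, the above inclusions show that $C(x,t\,r(x))$ and $C(y,t\,r(y))$ have the same set of $B$-patterns. The remaining values of $t$ have measure at most $2\epsilon n_B$. Therefore
\[
|f^0_B(x)-f^0_B(y)|_1\le\frac{12\,D\,n_B}{r(x)},
\]
which tends to $0$ as $x\to\infty$.

\medskip

(G3) We have $gC(x,R)=C(gx,R)$. So $gf^0(x)$ and $f^0(gx)$ are the images, under the same map $R\mapsto C(gx,R)$, of the uniform probability measures on $[r(x),2r(x)]$ and $[r(gx),2r(gx)]$. Since $|r(gx)-r(x)|\le d(o,go)$ and $r(x)\to\infty$, the $L^1$-distance between the densities of these two measures tends to $0$.

\medskip

(G4) Let $V$ be a neighborhood of infinity with $f^0_B(V)\subseteq P_B$. Subdivide $V$ so that the closed star of each vertex $v$ is sent by $f^0_B$ into the open star of some vertex $S_v$ of $P_B$. Then $v\mapsto S_v$ defines a simplicial approximation $\phi$ of $f^0_B$, which is homotopic to $f^0_B$.

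For a simplex $\sigma$ of the subdivision, let $S_\sigma$ be the largest of the sets $S_v$ with $v\in\sigma$. Then $s_B\circ\phi$ sends $\sigma$ into $U(S_\sigma)$. If $x\in\sigma$, then $S_\sigma$ belongs to the support of $f^0_B(x)$, so $S_\sigma=\omega_B(C(x,R))$ for some $R\ge 2$. Since $\iota(x)\in C(x,2)$, the map $\iota$ also sends $\sigma$ into $U(S_\sigma)$. By (T1), the maps $s_B\circ\phi$ and $\iota$ are homotopic in $U_B$.
\end{proof}

\subsection{Reaching every boundary point}

The map $f^0$ might accumulate on a proper subset of $Z$, whose shape we do not control. In order to make $X$ dense, we will modify $f^0$ on a sparse family of balls. We fix a word length $|\cdot|$ on $G$, associated to a finite symmetric generating set.

\begin{lemma}\label{generic-rose}
For all $n\ge 1$, there exists $L(n)$ such that every rose is within distance $L(n)$ of a rose $x$ satisfying $d(x,gx)>n$ for all $g\neq 1$ with $|g|\le n$.
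\end{lemma}

\begin{proof}
Every nontrivial conjugacy class of $G$ is infinite. This follows for instance from the $C^*$-simplicity of $\Out(F_N)$ for $N\ge3$, due to Bridson and de la Harpe \cite{BdlH04}.

Let $F$ be the finite set of all $h\neq 1$ such that $d(o,ho)\le n$. For any finite set $F'\subseteq G$, the elements $v$ such that $vFv^{-1}$ meets $F'$ form a finite union of cosets of centralizers of nontrivial elements. These centralizers have infinite index, so by Neumann's lemma \cite{Neu54} the cosets do not cover $G$. Let $M$ be the number of elements of length at most $n$. We can thus choose $v_0,\dots,v_M$ inductively, so that the sets $v_jFv_j^{-1}$ are pairwise disjoint.

Let $uo$ be a rose, with $u\in G$. The set $\{u^{-1}gu\mid |g|\le n\}$ has $M$ elements, so it misses some $v_jFv_j^{-1}$. Then $x:=uv_jo$ has the required property, and $d(uo,x)=d(o,v_jo)$. We take $L(n):=\max_j d(o,v_jo)$.
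\end{proof}

\begin{prop}\label{dense}
There exists a gluing map $f$ such that for all $z\in Z$, there is a sequence $(y_n)$ going to infinity in $X$ with $f_B(y_n)\to z_B$ for all $B$.
\end{prop}

\begin{proof}
Let $(z^i)_{i\ge 1}$ be a sequence in $Z$ all of whose tails are dense.

\medskip

\noindent\textit{Step 1: Choosing the balls.} We proceed by induction on $i$. Let $A_i^+$ be the union of the sets $gA_i$ with $|g|\le 5i$. Let $B'\supseteq A_i^+$ be a finite set, whose size will be specified below. Write
\[
z^i_{B'}=\sum_{j=1}^k t_j\delta_{S_j},\qquad S_1\subseteq\dots\subseteq S_k,
\]
and choose a convex set $C\subseteq U_{B'}$ such that $\omega_{B'}(C)=S_k$. The sets $C_j:=C\cap U(S_j)$ are nested, and $\omega_{B'}(C_j)=S_j$. Choose $\mu\in C$ and $\rho\in\Min(\mu)$. Let $x_i$ be a rose within distance $L(10i)$ of $\rho$, given by Lemma \ref{generic-rose} for $n=10i$. The closed balls of radius $5i$ centered at the points $gx_i$ with $|g|\le 5i$ are then pairwise disjoint. Let $\Omega_i$ be their union, and let $C^+$ be the convex hull of $\{\mu\}\cup C(x_i,3r(x_i))$.

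Since $\rho\notin B'$, we can make $x_i$ as far from $o$ as we wish by taking $B'$ large. We can therefore ensure the following.
\begin{itemize}
\item[(a)] The set $\Omega_i$ is disjoint from $\Omega_1,\dots,\Omega_{i-1}$, and from the ball of radius $i$ centered at $o$.
\item[(b)] We have $C^+\subseteq U_{A_i^+}$. This follows from $(*)$, once $3r(x_i)\ge L(10i)$.
\item[(c)] If $|g|\le 5i$ and $d(y,gx_i)\le 5i$, then $C(y,2r(y))\subseteq gC^+$. Indeed $|r(y)-r(x_i)|$ is bounded in terms of $i$ alone, so $5i+2r(y)\le 3r(x_i)$ when $x_i$ is far enough.
\end{itemize}

\noindent\textit{Step 2: Defining $f$.} With the sets chosen at stage $i$, consider the flags
\[
\xi_0:=\sum_{j=1}^k t_j\delta_{C_j},\qquad\xi_1:=\delta_C,\qquad\xi_2:=\delta_{\{\mu\}},\qquad\xi_3:=\delta_{C^+}.
\]
Let $y\in\Omega_i$, and let $g$ be the unique element with $|g|\le 5i$ and $d(y,gx_i)\le 5i$. Let $\gamma_y$ be the path defined on $[0,+\infty)$ which takes the values
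\[
g\xi_0,\quad g\xi_1,\quad g\xi_2,\quad g\xi_3,\quad f^0(y)
\]
at the times $0,1,2,3,4$, is affine in between, and is constant after time $4$. We have $C_j\subseteq C$ and $\mu\in C\cap C^+$. Together with (c), this shows that the supports of any two consecutive terms have a totally ordered union. So $\gamma_y$ is a path of flags, and it is $2$-Lipschitz. We let
\[
\tau(y):=\frac{|g|+d(y,gx_i)}{i},\qquad f(y):=\gamma_y(\tau(y)).
\]
Outside the sets $\Omega_i$, we let $f:=f^0$. We say that $y$ is \emph{modified} if it belongs to some $\Omega_i$ and $\tau(y)<4$. We have $f=f^0$ at all other points. If modified points go to infinity, then so do their indices $i$.

\medskip

\noindent\textit{Step 3: The map $f$ is a gluing map.} The balls form a locally finite family by (a), and $f=f^0$ near the frontier of each of them. So $f$ is continuous. The sets $C_j$, $C$, $\{\mu\}$ and $C^+$ are all $A_i^+$-admissible, using (b) for the last one. Their translates by elements of length at most $5i$ are thus $A_i$-admissible. Given $B$, it follows that for all $y\in\bigcup_i\Omega_i$ outside a bounded set, the whole path $\pi_B\circ\gamma_y$ lies in $P_B$. This proves (G1). Moreover, the formula
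\[
(y,t)\mapsto\pi_B\bigl(\gamma_y((1-t)\tau(y)+4t)\bigr),
\]
extended by $f^0_B$ outside the sets $\Omega_i$, defines a homotopy in $P_B$ from $f_B$ to $f^0_B$ near infinity. So (G4) follows from Proposition \ref{averaging}.

For (G2), let $d(y,y')\le D$. By Proposition \ref{averaging} and symmetry, we may assume that $y$ is modified, with index $i\ge D$. Then $y'$ lies in the same ball of $\Omega_i$ as $y$, and $|\tau(y)-\tau(y')|\le D/i$. The paths $\gamma_y$ and $\gamma_{y'}$ take the same values at the times $0,1,2,3$. Hence
\[
|f_B(y)-f_B(y')|_1\le\frac{2D}{i}+|f^0_B(y)-f^0_B(y')|_1,
\]
and both terms tend to $0$ as $y\to\infty$.

For (G3), let $h\in G$. We may assume that one of $y$ and $hy$ is modified, with index $i\ge|h|$. Then both lie in $\Omega_i$, in balls centered at $gx_i$ and $hgx_i$ for some $g$, and $|\tau(hy)-\tau(y)|\le|h|/i$. The paths $\gamma_{hy}$ and $h\gamma_y$ take the same values at the times $0,1,2,3$. Hence
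\[
|f(hy)-hf(y)|_1\le\frac{2|h|}{i}+|f^0(hy)-hf^0(y)|_1,
\]
and again both terms tend to $0$.

\medskip

Finally, we have $\tau(x_i)=0$, so $f(x_i)=\xi_0$, and $f_B(x_i)=z^i_B$ for all $B\subseteq A_i$. Every $z\in Z$ is the limit of a subsequence of $(z^i)$. The corresponding subsequence of $(x_i)$ has the required property.
\end{proof}

\section{End of the proof of the main theorem}\label{sec-end}

We fix a gluing map $f$ given by Proposition \ref{dense}.

\subsection{The compactification}

Let $X\cup\{\infty\}$ be the one-point compactification of $X$. We topologize $\widehat X:=X\sqcup Z$ as a subspace of the compact metrizable space
\[
(X\cup\{\infty\})\times\prod_B Q_B,
\]
by sending $x\in X$ to $(x,(f_B(x))_B)$, and $z\in Z$ to $(\infty,(z_B)_B)$. A sequence $(x_n)$ in $X$ thus converges to $z\in Z$ if and only if it goes to infinity and $f_B(x_n)\to z_B$ for all $B$.

\begin{prop}\label{compactification}
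The space $\widehat X$ is compact and metrizable, and it contains $X$ as a dense open subset. It is small at infinity, and $G$ acts on it by homeomorphisms.
\end{prop}

\begin{proof}
Since the maps $f_B$ are continuous, $X$ embeds in $\widehat X$ as an open subset. Suppose that $x_n\to\infty$, and that $f_B(x_n)$ converges for every $B$. The limits are compatible with restrictions, and they belong to the complexes $P_B$ by (G1). So they define a point of $Z$. As $Z$ is compact, it follows that $\widehat X$ is closed in the product, hence compact. Density of $X$ is given by Proposition \ref{dense}, and smallness at infinity by (G2).

Let $g\in G$. It acts continuously on $X$ and on $Z$. If a sequence $(x_n)$ in $X$ converges to $z\in Z$, then
\[
|f_{gB}(gx_n)-gf_B(x_n)|_1\le|f(gx_n)-gf(x_n)|_1\to 0
\]
by (G3). So $f_{gB}(gx_n)$ converges to $g(z_B)=(gz)_{gB}$ for all $B$, that is, $gx_n\to gz$. Hence $g$ acts continuously on $\widehat X$.
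\end{proof}

\subsection{The compactification is cell-like.}

\begin{lemma}\label{ladder}
There exist an exhaustion $B_1\subseteq B_2\subseteq\dots$ of $\Ro$ by finite sets, and neighborhoods of infinity $V_1\supseteq V_2\supseteq\dots$ with empty intersection, with the following properties, where $P_k:=P_{B_k}$. The map $f_{B_k}$ restricts to a map $f_k:V_k\to P_k$, and there are continuous maps $h_k:P_{k+1}\to V_k$ such that
\begin{itemize}
\item the map $f_k\circ h_k$ is homotopic to $\res:P_{k+1}\to P_k$, and
\item the map $h_k\circ f_{k+1}$ is homotopic to the inclusion $V_{k+1}\to V_k$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose $B_k$ and $V_k$ inductively, so that $B_k\supseteq A_k$, the set $V_k$ misses the ball of radius $k$ centered at $o$, and (G1) and (G4) hold for $B_k$ on $V_k$. Given $B_k$ and $V_k$, Proposition \ref{end} provides $B_{k+1}$ and a morphism $m:U_{B_{k+1}}\to V_k$. We then take $V_{k+1}$ small enough that the second assertion of that proposition also holds on it.

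The morphism $m\circ s_{B_{k+1}}$ goes between CW complexes, so it is represented by a continuous map $h_k$. By (G4) and Propositions \ref{end} and \ref{model}, we have the following equalities of morphisms $P_{k+1}\to U_{B_k}$ in $\mathcal H$:
\[
s_{B_k}\circ f_k\circ h_k=\iota\circ m\circ s_{B_{k+1}}=s_{B_{k+1}}=s_{B_k}\circ\res .
\]
Since $s_{B_k}$ is invertible in $\mathcal H$, this gives the first assertion. Similarly $h_k\circ f_{k+1}=m\circ\iota$ in $\mathcal H$, which gives the second one.
\end{proof}

\begin{prop}\label{cell-like}
The space $\widehat X$ is cell-like.
\end{prop}

\begin{proof}
Let $Y_k$ be the space obtained from $X\sqcup P_k$ by identifying every $x\in V_k$ with $f_k(x)$. It is compact and Hausdorff, since it is obtained by attaching to $P_k$ the closure of $X\smallsetminus V_k$, which is a finite complex. We have $\res\circ f_{k+1}=f_k$ on $V_{k+1}$. So the identity of $X$ and the restriction maps induce maps $Y_{k+1}\to Y_k$.

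There are compatible continuous maps $\widehat X\to Y_k$, given by the quotient map on $X$ and by $z\mapsto z_{B_k}$ on $Z$. A point of $\varprojlim Y_k$ either has a coordinate in some $X\smallsetminus V_k$, in which case it comes from a unique point of $X$, or has all its coordinates in the complexes $P_k$, in which case it comes from a unique point of $Z$. So $\widehat X\to\varprojlim Y_k$ is a continuous bijection, hence a homeomorphism. Every continuous map from $\widehat X$ to a finite complex therefore factors, up to homotopy, through some $Y_k$ (see \cite[Chapter I]{MS82}). It thus suffices to show that $Y_{k+2}\to Y_k$ is nullhomotopic for all $k$.

Let $M_k$ be the mapping cone of $f_k:V_k\to P_k$. Consider the double mapping cylinder $X\cup(V_k\times[0,1])\cup P_k$. Its natural map to $Y_k$ is a homotopy equivalence, because $V_k$ is a subcomplex of $X$. Its map to $M_k$ obtained by collapsing $X$ is also a homotopy equivalence, because $X$ is contractible. These equivalences commute with the bonding maps. So, denoting the bonding maps between cones by $b_k:M_{k+1}\to M_k$, we have to show that $b_k\circ b_{k+1}$ is nullhomotopic.

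Let $c_k:M_k\to\Sigma V_k$ be the map to the suspension which collapses $P_k$. By Lemma \ref{ladder}, the restriction of $b_k$ to $P_{k+1}$ is homotopic to $f_k\circ h_k$, which is nullhomotopic in $M_k$. By the homotopy extension property, we get $b_k\simeq u\circ c_{k+1}$ for some map $u:\Sigma V_{k+1}\to M_k$. Let $j:V_{k+2}\to V_{k+1}$ be the inclusion. Using Lemma \ref{ladder} again, we have
\[
c_{k+1}\circ b_{k+1}=\Sigma j\circ c_{k+2}\simeq\Sigma h_{k+1}\circ\Sigma f_{k+2}\circ c_{k+2}.
\]
The map $\Sigma f_{k+2}\circ c_{k+2}$ is nullhomotopic, being the composition of two consecutive maps in the cofiber sequence of $f_{k+2}$. Hence $b_k\circ b_{k+1}$ is nullhomotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-main}]
Combine Propositions \ref{compactification} and \ref{cell-like}.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{intro-slow}]
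Let $u$ be a continuous map from a neighborhood of infinity to a finite complex, and choose $k$ such that $u$ is defined on $V_k$. By Lemma \ref{ladder}, the restriction of $u$ to $V_{k+1}$ is homotopic to $(u\circ h_k)\circ f_{k+1}$. This map is slowly oscillating, because $f_{k+1}$ is, and $u\circ h_k$ is uniformly continuous on the compact space $P_{k+1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-cor}]
Carlsson and Pedersen \cite{CP98} proved the two splitting statements for every group $\Gamma$ with a finite classifying space such that $E\Gamma$ has an equivariant compactification which is \v{C}ech contractible and small at infinity. A torsion-free subgroup of finite index in $G$ acts freely and cocompactly on the contractible complex $X$. So Theorem \ref{intro-main} provides such a compactification, and the first assertion follows.

Since $\widehat X$ is cell-like, its reduced \v{C}ech cohomology vanishes. The exact sequence of the pair $(\widehat X,Z)$ therefore identifies the reduced \v{C}ech cohomology of $Z$ in degree $k$, equivariantly, with
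\[
\check H^{k+1}(\widehat X,Z;\mathbb Z)\cong H^{k+1}_c(X;\mathbb Z)\cong H^{k+1}(G;\mathbb ZG).
\]
Bestvina and Feighn \cite{BF00} proved that $G$ is a virtual duality group of dimension $2N-3$. So this group vanishes unless $k=2N-4$, in which case it is the dualizing module.
\end{proof}

\end{document}
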